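\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\renewcommand{\O}{{\mathcal O}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\VV}{{\mathbb V}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\ot}{\otimes}
\newcommand{\wt}{\widetilde}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ch}{\operatorname{ch}}

\title{Schottky problem via Fourier-Mukai transform.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
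\sloppy

The line bundles on the theta divisor from which Beilinson and
Polishchuk reconstruct a curve turn out to characterize Jacobians
among all complex principally polarized abelian varieties.
This answers, over $\C$, the question that closes their paper.

\section{Statement of the theorem.}

\subsection{} The ground field is $\C$. Let $J$ be a principally
polarized abelian variety of dimension $g$, let
$\Theta=\{\theta=0\}$ be a symmetric theta divisor, and let $\nu$ be
the involution of $\Theta$ induced by $-1$. We write
$j:\Theta^{ns}\hookrightarrow J$ for the inclusion of the smooth locus
and $\cF$ for the Fourier-Mukai transform \cite{Muk}.
Following \cite{BP}, put
$$A(J)=\Pic(\Theta^{ns})/j^*\Pic(J),$$
and let $\cT$ consist of those $L\in\Pic(\Theta^{ns})$ which generate
$A(J)$ and satisfy $L\ot\nu^*L\simeq\omega_{\Theta^{ns}}$.
If $\cT\ne\emptyset$ then $\nu=-1$ on $A(J)$.

\subsection{} For the Jacobian of a smooth curve $C$ of genus $g\ge3$
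it is proved in \cite{BP} that $A(J)$ is $\Z$ or $\Z/2\Z$, that
$\cT\neq\emptyset$, and that for $L\in\cT$ the complex
$\cF(j_*L)[g-1]$ is a line bundle of degree $g-1$ on a translate of
$\pm C$. The authors ask whether $A(J)=0$ or $\cT=\emptyset$ for every
$J$ outside the closure of the Jacobian locus. They check this when
$\dim\Sing\Theta<g-4$, and for a general fourfold with a vanishing
theta constant.

\subsection{Theorem.}\label{t1} Let $g\ge3$. Then $J$ is the polarized
Jacobian of a smooth curve if and only if $A(J)\ne0$ and
$\cT\ne\emptyset$. Consequently, for any $J$ with $A(J)\ne0$ and any
$L\in\cT$, the complex $\cF(j_*L)[g-1]$ is a line bundle of degree
$g-1$ on a smooth curve whose Jacobian is $J$.

\smallskip
We obtain this from a more precise statement.

\subsection{Theorem.}\label{t2} Suppose that $\Theta$ is irreducible
and $A(J)\ne0$. Then $J$ is a Jacobian in each of the following cases:

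(a) $\nu=-1$ on $A(J)$;

(b) $J$ is simple and $g\ge5$.

\subsection{}\label{tools} Let $\Theta$ be irreducible. It is then
normal with rational singularities \cite{EL}. We rely on three results
from recent preprints. The first two are due to Meng--Popa \cite{MeP}
and Huang--Jiang \cite{HJ}. The third is the $\Gamma_{00}$ conjecture,
proved by Grushevsky--Shatsila \cite{GS}.

(i) If $\dim\Sing\Theta=g-3$ then $J$ is a hyperelliptic Jacobian.

(ii) Let $0\ne I\subsetneq\O_J$ be an ideal with
$H^i(I(2\Theta)\ot P)=0$ for all $i>0$ and $P\in\Pic^0(J)$. Then its
zero scheme is integral and has minimal cohomology class.

(iii) Let $\Lambda\subset H^0(\O(2\Theta))$ be the span of $\theta^2$
and of all $\theta\,\partial_k\partial_l\theta-
\partial_k\theta\,\partial_l\theta$; it has dimension $1+g(g+1)/2$.
Put $\theta_a(z)=\theta(z+a)$. If $g\ge4$ and
$\theta_a\theta_{-a}\in\Lambda$ for all $a$ in a subvariety of positive
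dimension, then $J$ is a Jacobian.

We also borrow from \cite{MeP} and \cite{HJ} the idea of exploiting the
trivial action of the transposition on the convolution square of
$\O(\Theta)$. There it is applied to ideals as in (ii). Our ideal does
have higher cohomology, and most of the work goes into controlling it
along abelian subvarieties. The link between class groups and Hodge
theory used in \ref{defZ} is known (cf.\ \cite{PaP}), and the
computation in \ref{end} is modelled on the theta duality of \cite{PP}.

\section{Proof of the theorem.}

\subsection{}\label{red} Suppose first that $\Theta$ is reducible and
$g\ge3$. Let $U_1,U_2$ be two components of $\Theta^{ns}$. Each
generates an abelian subvariety of dimension $\ge g-1$, so the kernel
of $\Pic(J)\to\Pic(U_k)$ is a countable union of sets of dimension
$\le1$. Send $P\in\Pic^0(J)$ to the bundle which is $P$ on $U_1$ and
trivial elsewhere. Its class in $A(J)$ vanishes only if $P$ lies in the
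sum of the two kernels. So $A(J)$ is uncountable and $\cT=\emptyset$.
Therefore \ref{t1} follows from \ref{t2}(a) and \cite{BP}.

We turn to \ref{t2}. It is classical for $g\le3$. By \ref{tools}(i) we
may assume that $g\ge4$ and $\dim\Sing\Theta\le g-4$. Then
$\Pic(\Theta)=\Pic(J)$ by the Lefschetz theorem. Moreover, $A(J)$ has
no torsion. Indeed, a torsion class gives, locally on $\Theta$, a
cyclic \'etale cover of the smooth locus, and this cover extends by
purity for complete intersections (\cite{SGA2}, X 3.4).

\subsection{} Let $g=4$. The group $A(J)$ embeds into the sum of the
local class groups. If all singular points are nodes fixed by $\nu$,
then $\nu$ preserves the rulings of their tangent cones, so $\nu=1$ on
$A(J)$. This contradicts (a).

Hence the scheme $\theta=d\theta=0$ contains a symmetric subscheme $Z$
of length two. Since $|2\Theta|$ embeds the Kummer variety, the
sections of $\O(2\Theta)$ which vanish on $Z$ together with their first
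derivatives form a space of dimension $16-5=11$. It contains $\Lambda$,
so it equals $\Lambda$. It also contains $\theta_a\theta_{-a}$ whenever
$\theta_a|_Z=0$. This is two conditions on $a$, satisfied by $a=0$.
So \ref{tools}(iii) applies.

\subsection{}\label{hodge} In the rest of the proof $g\ge5$ and
$d=g-4$. Both (a) and (b) imply the following property, which is all we
shall use:

\smallskip
($*$) if $X\subset J$ is an abelian subvariety and $W\subset\Theta$ is
a prime divisor not dominating $J/X$, then
$[W]\in[\Theta]\cdot H^2(J,\Q)$, provided $\dim X\ge2$.

\smallskip\noindent
In case (b) there is nothing to check. In case (a) the divisor
$W+\nu W$ comes from $\Pic(J)$, and $[\nu W]=[W]$ in $H^4(J,\Q)$.

Put $M=\O(\Theta)$ and $P_a=t_a^*M\ot M^{-1}$, so that $\theta_a$ spans
$H^0(M\ot P_a)$. For a sheaf $E$ we write $E_b$ for its direct image
under translation by $b$. The derived convolution is denoted by $*$;
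the functor $\cF$ turns it into the tensor product. For
$P\in\Pic^0(J)$ let $\LL_P$ be the corresponding unitary local system.

We use mixed Hodge modules \cite{Sa} and two facts about them on
abelian varieties (\cite{PS}, \cite{Sc}). First, the twist by a general
$\LL_P$ has cohomology only in degree $0$. Second, the set of $P$ for
which a given Hodge graded piece of this cohomology is nonzero is a
finite union of torsion translates of abelian subvarieties.

Let $\cW\subset\O(*\Theta)$ be the submodule such that $\cW/\O$ is the
intersection module $\IC$ of $\Theta$, and let $\cC=\O(*\Theta)/\cW$.
As $\Theta$ has rational singularities, $F_0\cW=F_0\O(*\Theta)=M$.
Write
$$F_1\cW=I(2\Theta),\qquad F_1\O(*\Theta)=I_1(2\Theta).$$
Here $I_1$ is the first Hodge ideal \cite{MuP} and $I$ is its weighted
version \cite{O}. The ideal $I$ contains $\theta$ and its first
derivatives. Its zero scheme $S$ is symmetric. The sheaf
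$F_1\cC=(I_1/I)(2\Theta)$ is killed by the ideal of the reduced scheme
$\Sing\Theta$, because $F_0\cC=0$.

By \cite{MuP}, Theorem 28.2, the ideal $I_1$ has the vanishing property
of \ref{tools}(ii). So its zero scheme $S_1$ is empty or integral, and
\begin{equation}\label{S1}
H^d(\O_{S_1}(2\Theta)\ot P)=0\quad\text{for all }P\in\Pic^0(J).
\end{equation}
If $S_1$ is a curve then $J$ is a Jacobian by the Matsusaka--Ran
criterion. Thus for $g=5$ we may assume that $S_1$ is finite.

Let $q:J\to J/X$ be a quotient and $i\ge1$. By hard Lefschetz,
$\cH^iq_*(\cW\ot\LL_P)$ is the kernel of the Gysin map on
$\cH^iq_*(\IC\ot\LL_P)$; in particular it is pure. Since $M$ is ample,
strictness gives
\begin{equation}\label{F1}
F_0\cH^iq_*(\cW\ot\LL_P)=0,\qquad
F_1\cH^iq_*(\cW\ot\LL_P)=R^iq_*(I(2\Theta)\ot P).
\end{equation}
For $X=J$ this reads
\begin{equation}\label{gysin}
H^i(I(2\Theta)\ot P)=\ker\bigl(IH^{g-2,i+1}(\Theta,\LL_P)\to
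H^{g-1,i+2}(J,\LL_P)\bigr).
\end{equation}

\subsection{}\label{defZ} We have $IH^2(\Theta)=H^2(\Theta^{ns})$, and
$\Pic^0(J)$ surjects onto $\Pic^0$ of a resolution of $\Theta$. So a
line bundle on $\Theta^{ns}$ whose rational Chern class comes from $J$
is torsion in $A(J)$. By \ref{red} it follows that
$IH^{1,1}(\Theta)\ne H^{1,1}(J)$. Then \eqref{gysin} and duality give
$$H^d(\O_S(2\Theta))=H^{d+1}(I(2\Theta))\ne0.$$
Equivalently, there is a nonzero map
$c:\O_S(2\Theta)\to\omega_S=\mathcal Ext^4(\O_S,\O_J)$. We may assume
that its support is connected. Its image is $\O_Z(2\Theta)$ for a
connected subscheme $Z\subset S$ of pure dimension $d$ without embedded
points. Thus
$$c:\O_Z(2\Theta)\hookrightarrow\omega_Z.$$
We also view $c$ as a functional on $H^d(\O_Z(2\Theta))$, and as an
element of
$\Ext^4(\O_Z(2\Theta),\O_J)=\Ext^3(I_Z(2\Theta),\O_J)$. Put
$$N=\O_Z(\Theta),\qquad V=\{a\in J:\ \theta_a|_Z=0\}.$$

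\subsection{Proposition.}\label{p1} Let $a\notin V$. Then
$H^0(N\ot P_a)$ is spanned by $\theta_a$, one has $H^k(N\ot P_a)=0$ for
$0<k<d$, and $\dim H^d(N\ot P_a)\le1$.

\subsection{Proposition.}\label{p2} One has $\dim V\le2$.

\smallskip
The proofs are in \ref{p1p} and \ref{p2p}. First we deduce the theorem.

\subsection{}\label{end} The class $c$ is a morphism
$I_Z(\Theta)\to M^{-1}[3]$. Its transform is a morphism
$$K:=\cF(I_Z(\Theta))\to M[-d-1].$$
On the fibre at $a$ the latter is dual to
$\theta_{-a}\mapsto\theta_{-a}c$, so it is nonzero exactly when
$-a\notin V$. By \ref{p1} it is an isomorphism off $V\cup(-V)$.
Its cone is locally a complex of vector bundles in degrees
$-1,\dots,d+1$. This complex has length $g-2$, and by \ref{p2} it is
exact off a set of codimension $\ge g-2$. By the acyclicity lemma it
has cohomology only in the top degree. Hence
$$K=I_{V'}(\Theta)[-d-1]$$
for a subscheme $V'$ with support $-V$.

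Since $\dim Z=d$, we have $\ch_k\cF(N)=0$ for $k>d$. So
$\ch_kK=\ch_kM^{-1}$ in this range, that is,
$$\ch_k\O_{V'}(\Theta)=(1+(-1)^{g-k})[\Theta]^k/k!\qquad(k>d).$$
Therefore $\dim V=2$ and $\chi(\O_{V'})=g(g-1)+2$. Next,
$$R\Gamma(I_Z(2\Theta))=R\Hom(M^{-1},I_Z(\Theta))
=R\Hom(M[-g],K)=R\Gamma(I_{V'})[3],$$
and here $c$ corresponds to the inclusion $I_{V'}\subset\O_J$. It
follows that $H^k(I_{V'})=0$ for $k\le2$. So $h^0(\O_{V'})=1$,
$h^1(\O_{V'})=g$ and $h^2(\O_{V'})=g^2+1$. The space
$$\Lambda_0=\ker\bigl(c:H^0(I_Z(2\Theta))\to H^3(\O_J)\bigr)
\simeq H^2(\O_{V'})/H^2(\O_J)$$
thus has dimension $g^2+1-\binom g2=\dim\Lambda$.

Any $s\in\Lambda$ lies in $I_Z$ together with its first derivatives.
Translating $s$ infinitesimally, we see that it is killed by
$H^1(\O_J)$ in $H^*(I_Z(2\Theta))$. Then so is $c(s)\in H^3(\O_J)$,
whence $c(s)=0$. Therefore $\Lambda=\Lambda_0$.

For $a\in V$ the section $\theta_a\theta_{-a}$ is a composition
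$\O_J\to M\ot P_{-a}\to I_Z(2\Theta)$, and
$\Ext^3(M\ot P_{-a},\O_J)=0$. So
$\theta_a\theta_{-a}\in\Lambda_0=\Lambda$, and $J$ is a Jacobian by
\ref{tools}(iii).

\subsection{} To prove the propositions we study the sets
$$\Delta_i=\{b\in J:\ H^i(I\ot M\ot M_b)\ne0\},\qquad i\ge1.$$
They are empty for $i>d+1$. A component $R$ of $\Delta_i$ is a torsion
translate of an abelian subvariety $Y$. Let $X$ be the complementary
subvariety, $x=\dim X$, $y=\dim Y$, and let $q:J\to J/X$ be the
projection. The bundles $M\ot M_b$, $b\in R$, have the form
$M^2\ot P\ot q^*Q$, where $P$ is a fixed torsion bundle and
$Q\in\Pic^0(J/X)$.

Recall that $X\cap Y$ is the kernel of the polarization $M|_X$, and
that $\theta$ pulls back to $X\times Y$ as $\sum s_k\boxtimes s'_k$ for
some bases $(s_k)$ of $H^0(M|_X)$ and $(s'_k)$ of $H^0(M|_Y)$
(see \cite{BL}, 12.1, and \cite{D1}).

\subsection{Lemma.}\label{jump} One has $x\ge i+2$. If equality holds,
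we call $R$ \emph{special}. In that case the support of
$R^iq_*(I(2\Theta)\ot P)$ is a nonempty divisor, and one of the
following holds:

(A) the class of $M|_X$ is divisible by an integer $>1$;

(B) $P|_X$ has order $m\ge2$, and for a general point $t$ of any
component of that divisor the fibre $\Theta_t=\Theta\cap q^{-1}(t)$ is
integral and splits into $m$ components on the cyclic cover $X'\to X$
defined by $P$.

\emph{Proof of the lemma.} Assume that $i\ge x-2$; then $y>0$. Put
$\cP=\cH^iq_*(\cW\ot\LL_P)$. For general $Q$, generic vanishing gives
\begin{equation}\label{gen}
H^i(I(2\Theta)\ot P\ot q^*Q)=H^0(F_1\cP\ot Q),
\end{equation}
so $F_1\cP\ne0$. The general fibre of $S\to J/X$ is empty or has
dimension $\le x-4$. So $F_1\cP$ is a torsion sheaf by \eqref{F1}.

Take a simple summand of $\cP$ with $F_1\ne0$. It is given by a
variation of Hodge structure $\VV$ on an open part of a subvariety
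$\Sigma$ of dimension $\sigma<y$. Let $\IC'=\IC[1-g]$. For general
$t\in\Sigma$ we have
$$\VV_t\subset H^k(\Theta_t,\IC'\ot\LL_P),\qquad F^p\VV_t\ne0,$$
where $k=g-1+i-\sigma$ and $p=g-2-\sigma$.

Consider the cone of $\Q_\Theta\to\IC'$. On a stratum of dimension $w$
its cohomology sheaves are in degrees $1\le l\le g-2-w$. Their stalks
are summands of $H^l$ of the fibres of a resolution. These have weights
$\le l$, and $\operatorname{gr}^0_F=0$ because the singularities are
rational (\cite{N}, Lemma 1.2). So their Hodge indices are at most
$l-1\le g-3-w$. The stratum meets $\Theta_t$ in dimension
$\le w-\sigma$. Hence the cohomology of the cone on $\Theta_t$, twisted
by $\LL_P$, has $F^p=0$. We conclude that
\begin{equation}\label{top}
F^p\VV_t\ \text{ lies in the image of }\ F^pH^k(\Theta_t,\LL_P).
\end{equation}
In particular $\dim\Theta_t\ge p$ and $2\dim\Theta_t\ge k$.

Let $W\subset\Theta$ be a prime divisor lying over $\Sigma$, and
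suppose $x\ge2$. On $X\times Y$ write $[\Theta]=\ell_X+\ell_Y$. By
($*$), $[W]=[\Theta]\alpha$. Let $\alpha_X\in H^2(X)$ and
$\alpha_Y\in H^2(Y)$ be the K\"unneth components of $\alpha$. Then
$\ell_X\alpha_X=0$, and the components of $[W]$ in $H^2(X)\ot H^2(Y)$
and $H^4(Y)$ are $\ell_X\alpha_Y+\alpha_X\ell_Y$ and $\ell_Y\alpha_Y$.

Suppose that $\dim\Theta_t=x$. Then $\sigma=y-2$, since $\Theta$ is
irreducible and ample, and $k\le2x$ gives $x\ge i+1\ge2$. Take
$W=q^{-1}(\Sigma)$. Its class lies in $H^4(Y)$, so $\alpha_X$ is a
multiple of $\ell_X$. Hence $\alpha_X=0$, $\alpha_Y=0$ and $[W]=0$,
which is absurd.

So $\dim\Theta_t=x-1$ and $\sigma=y-1$. Now $k=x+i\le2x-2$ forces
$i=x-2$. As $x\ge3$, we get $\alpha_X=0$ for every $W$ as above. So the
fibre $W_t$ has class proportional to $\ell_X$. The same is true of its
components, which are permuted by monodromy. Thus (A) holds if
$\Theta_t$ is not integral.

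Suppose that $\Theta_t$ is integral. By \eqref{top}, the Gysin map
$H^{2x-2}(\Theta_t,\LL_P)\to H^{2x}(X,\LL_P)$ has a kernel. So $\LL_P$
is trivial on the smooth locus of $\Theta_t$ but not on $X$. This is
(B).

\subsection{Corollary.}\label{base} Let $R$ be special.

(i) One has $y\ge2$. If $y=2$ then $g=5$, $x=3$, and (A) fails.

(ii) On every translate of $Y$ there is a divisor $E$ in the linear
system of $M$ which contains the scheme cut out by $S$ and is strictly
bigger than its divisorial part. In particular $S$ contains no
translate of $Y$.

\emph{Proof of the corollary.} (i) In case (A), $X\cap Y\supset X[r]$
for some prime $r$, so $y\ge x\ge3$. In case (B) the pull-back of $M$
to $X'$ is numerically $mD$, where $D$ is one of the $m$ components.
For a prime $r|m$ the polarization then vanishes on a hyperplane in
$H_1(X,\Z/r)$, so its kernel has dimension $\ge2x-2$. Hence $y\ge x-1$.

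(ii) Let $z\in X$. If $z$ is not a base point of $M|_X$, take for $E$
the restriction of $\Theta$ to $z+Y$. This works because $I$ contains
the derivatives of $\theta$. It remains to show that at a base point
the differentials of the sections of $M|_X$ span $T^*_zX$. For then the
derivatives of $\theta$ along $X$ give $x$ independent sections of $M$
on $z+Y$ vanishing on $S$, and any of them defines a suitable $E$.

In case (A) there are no base points. In case (B) let $f$ be an
equation of $D$, and let $z_1,\dots,z_m\in X'$ lie over $z$. The
products $\prod_{l=1}^m f(\cdot+u_l)$, with $\sum u_l$ suitably fixed,
are sections of the pull-back of $M$. We take their traces to $X$.

If $m\ge3$, choose general $u_l\in D-z_l$ for $l\ge2$. Then $u_1$ is
general in $X'$, as $D$ is ample. The product vanishes at
$z_2,\dots,z_m$ but not at $z_1$, so $z$ is not a base point.

If $m=2$ and $z$ is a base point, then in suitable trivializations
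$$f(z_1+u)f(z_2-u)+f(z_2+u)f(z_1-u)=0\quad\text{for all }u.$$
Take a general $u\in D-z_1$. Then $f(z_2+u)\ne0$, so $f(z_1-u)=0$, and
hence $f(z_2-u)\ne0$. Differentiation in $u$ gives
$df(z_1+u)f(z_2-u)=f(z_2+u)df(z_1-u)$. The differential of the trace at
$z$ is the sum of these two terms, a nonzero multiple of $df(z_1+u)$.
Such covectors span because $D$ is ample.

\subsection{Lemma.}\label{hom} The scheme $Z$ generates $J$. There is a
finite subgroup $\Gamma\subset J$ such that $\Hom(N_b,N)=0$ for
$b\notin\Gamma$. For $b\in\Gamma$ this space is spanned by an
isomorphism, and $P_b|_Z$ is trivial.

\emph{Proof of the lemma.} By \ref{hodge} the nilradical of $\O_Z$ is
killed by $I_1$ at the generic points of $Z$, hence everywhere. So if
$n$ is a nilpotent section of $P|_Z$, $P\in\Pic^0(J)$, then $nc$ is a
functional on $H^d(\O_{S_1}(2\Theta)\ot P^{-1})$. By \eqref{S1},
$n=0$. Since $Z$ is connected, it follows that a nonzero section of
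$P|_Z$ vanishes nowhere.

By \ref{jump} and \ref{base}(i) the set $\Delta_{d+1}$ is finite. If
$P|_Z$ is trivial then $H^d(\O_S(2\Theta)\ot P)\ne0$. So there are only
finitely many such $P$, and $Z$ generates $J$. A nonzero map $N_b\to N$
gives a nonzero section of $P_b|_Z$. So it is surjective, and therefore
an isomorphism, unique up to a scalar.

\subsection{Lemma.}\label{ext} If $R$ is special and $y\ge3$, then
$\Ext^1(N_b,N)=0$ for general $b\in R$.

\emph{Proof of the lemma.} Write $Z_t$ for the fibres of $Z\to J/Y$. By
\ref{base} they have dimension $\le y-1$. Equality holds over a closed
set $T$ of dimension $\le x-3$. Counting the dimension of
$\{(z,z')\in Z\times Z:z-z'\in R\}$, we see that $\Xi=Z\cap(Z+b)$ has
dimension $\le d-1$, and that its part $\Xi'$ of pure dimension $d-1$
lies over $T$.

The cone of $c:N\to R\mathcal Hom(N,\O_J)[4]$ is in degrees $\ge0$. No
associated point of its $\cH^0$ lies in $Z+b$ for general $b\in R$,
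since $Z$ contains no translate of $Y$. So $\Ext^1(N_b,N)$ injects into
$$\Ext^5(N_b\ot^LN,\O_J)=H^{d-1}(\Xi',M\ot M_b)^*.$$
Apply the Leray spectral sequence to $\Xi'\to T$. As $d-1=x+y-5$, it
suffices to check that $H^{y-1}(\Xi_t,M\ot M_b)=0$ for all $t$, and
that $\dim\Xi_t\le y-2$ and $H^{y-2}(\Xi_t,M\ot M_b)=0$ for general $t$
in each component of $T$.

The first group is a quotient of $H^{y-1}(E,M\ot M_b)=0$, with $E$ as
in \ref{base}(ii). Let $E'$ be the analogous divisor for $Z+b$. When
$b$ moves in $R$ it moves by translations. So for general $(t,b)$ the
scheme $\Xi_t$ is a proper subscheme of the complete intersection
$E\cap E'$. The dualizing sheaf of $E\cap E'$ is $M\ot M_b$, and
$H^0(\O_{E\cap E'})=\C$ since $y\ge3$. So the second group is dual to
$\Hom(\O_{\Xi_t},\O_{E\cap E'})=0$.

\subsection{Lemma.}\label{five} Let $R$ be special with $y=2$. Let
$S^Y$ be the reduced union of the curves in $S$ which lie in translates
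of $Y$. For general $b\in R$, every section of $M\ot M_b$ on $S$ agrees
on $S^Y$ with a section defined on $J$.

\emph{Proof of the lemma.} Here $g=5$, $x=3$, $i=1$, and we are in case
(B). Recall that $S_1$ is finite. So at a general point of a curve in
$\Sing\Theta$ the transversal singularity, in four variables, has
minimal exponent $\ge2$. It is therefore a node, and there $I$ is the
ideal of the curve (see \cite{MuP}, \cite{O}).

Let $\cW'\subset\O(*\Theta)$ be the preimage of the largest submodule
of $\cC$ vanishing at the generic points of $S^Y$. Write
$F_1\cW'=I'(2\Theta)$. Then $I\subset I'\subset I_{S^Y}$, and
$I'=I_{S^Y}$ off a finite set. Formulas \eqref{F1} and \eqref{gen} hold
for $\cW'$ as well. So it is enough to show that
$\cP\to\cH^1q_*(\cW'\ot\LL_P)$ vanishes on $F_1$.

Suppose it does not. Then it is injective on a simple summand with
$F_1\ne0$, supported on a curve $\Sigma$. So for general $t\in\Sigma$
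the values of the sections of $M^2\ot P$ on $q^{-1}(t)$ satisfy a
nontrivial linear relation at the points of $S^Y\cap q^{-1}(t)$. By
\eqref{top}, $F_1\cP$ has rank one on $\Sigma$. Hence, up to a scalar,
this is the only relation at the points of $S\cap q^{-1}(t)$.

We now write such a relation explicitly. On $X'$ the divisor $\Theta_t$
becomes $D+D'$, where $D'=\sum_{\gamma\ne1}\gamma D$ and $\gamma$ runs
over the deck group. Let $H$ be the divisor of the derivative $h$ of
$\theta$ in a direction of $Y$ transversal to $\Sigma$. The points of
$D\cap D'\cap H$ map to singular points of $\Theta$. As these are
transversal nodes, the three divisors meet transversally. For a section
$s$ of $M^2\ot P$, the residues of $s\,dz_1dz_2dz_3/(\theta h)$ at
these points add up to zero. A point $z\in D\cap\gamma D\cap H$ has the
same image in $X$ as exactly one other of them, namely $\gamma^{-1}z$.
The two residues add up to $1-\chi(\gamma)^{\pm1}$ times the first,
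where $\chi$ is the character of $P$. This factor is nonzero. So all
points of $D\cap D'\cap H$ occur in the relation, and they lie over
$S^Y$.

Let $t$ move along a curve $\Sigma'\subset Y$ lying over $\Sigma$. By
what we have shown, the set $D\cap D'\cap H\subset X'$ stays fixed. So
the infinitesimal variation $\dot f\in H^0(\O_D(D))$ of $D$ vanishes on
it. Since $H\equiv mD$, comparison of degrees shows that $\dot f$
vanishes on the reduced curve $D\cap D'$. Thus
$\dot f\in H^0(\O_D(D-D'))$.

This group is zero. For $m\ge3$ the bundle is negative. For $m=2$ it
comes from a nontrivial element of $\Pic^0(X')$, since otherwise
$\O(D)$ would descend to $X$ and (A) would hold. So $D$ is constant,
and on $X\times\Sigma'$ we have $\theta=s\boxtimes s'$. At a zero of
$s'$ we get a translate of $X$ which is a divisor in $\Theta$. We saw
in the proof of \ref{jump} that this contradicts ($*$).

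\subsection{}\label{p1p}\emph{Proof of Proposition \ref{p1}.}

Put $N'=(-1)^*N$ and $B=I(\Theta)*M$. Both $N$ and $N'$ are quotients
of $\O_S(\Theta)$. Restricting the two factors in the two possible ways
and subtracting, we get a morphism
$$\delta:\O_S(\Theta)*M\to N*N',\qquad
\tau(z,w)\mapsto\tau(z,w)-\tau(w,z).$$
The transposition acts trivially on $M*M$, because $\cF(M)$ is a line
bundle. So $\delta$ vanishes on $M*M$, and it factors through a
morphism $u:B[1]\to N*N'$.

The derived fibre of $B$ at $b$ is $R\Gamma(I\ot M\ot M_b)$. Off
$\Delta=\bigcup\Delta_i$ the complex $B[1]$ is in degree $-1$, while
$N*N'$ is in degrees $\ge0$. Hence $u$ lifts to
$R\Gamma_\Delta(N*N')$, the complex of local cohomology sheaves.

By \ref{jump} and the acyclicity lemma,
$\cG=R\mathcal Hom(B,\O_J)$ is a sheaf. Its projective dimension at a
scheme point $\eta\in\Delta$ is the largest $i$ with
$\eta\in\Delta_i$. So its depth at $\eta$ is $\ge2$, with equality only
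at the generic points of special components. Thus
$\cH^k_\Delta(\cG)=0$ for $k<2$, and every associated point of
$\cH^2_\Delta(\cG)$ is such a generic point.

Let $N^*=(-1)^*R\mathcal Hom(N,\O_J)[g]$ be the dual of $N$ with
respect to convolution. The class $c$ gives a morphism
$N'\to N^*[-d]$, which turns $u$ into
$$u':B[d+1]\to N*N^*.$$
The complex $\cE=R\mathcal Hom(N*N^*,\O_J)[g]$ has derived fibres
$R\Hom(N_b,N)^*$, so it is in degrees $\le0$. By \ref{hom} the sheaf
$\cH^0\cE$ has one-dimensional fibres on $\Gamma$ and vanishes
elsewhere. Its scheme-theoretic support is the stabilizer of the
isomorphism class of $N$. This is a group scheme, hence reduced. So
$\cH^0\cE\simeq\O_\Gamma$.

Dualizing, the lift of $u$ yields a morphism
$\cE\to R\Gamma_\Delta(\cG)[3]$. Its restriction to $\tau_{\le-1}\cE$
amounts to a map of sheaves
$$\alpha:\cH^{-1}\cE\to\cH^2_\Delta(\cG).$$
We claim that $\alpha=0$. It suffices to check this at the generic
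point $\eta$ of a special component $R$. If $y\ge3$ then $\cH^{-1}\cE$
vanishes at $\eta$ by \ref{ext}.

If $y=2$ then $B[1]$ is in degrees $\le0$ at $\eta$. So the lift of $u$
vanishes at $\eta$ as soon as $\cH^0(\delta)$ does. The surface
$Z\times(-Z)$ contributes at $\eta$ only through components mapping
onto $R$. These are generically reduced and lie in $S^Y\times S^Y$. By
\ref{five}, on the fibre over a general $b\in R$ any $\tau$ agrees
along $S^Y$ with a section of $M\ot M_b$ on $J$. Such a section is
invariant under the transposition. So $\cH^0(\delta)=0$ at $\eta$, and
the claim follows.

Consequently the morphism $\cE\to\cG[3]$ factors through $\cH^0\cE$.
In other words, $u'$ factors as
$$B[d+1]\to\O_\Gamma\to N*N^*.$$

Fix $a\notin V$ and put $H_a^k=H^k(N\ot P_a)$. Twist by $P_a$ and take
cohomology. An element $f\in H^d(\O_S(\Theta)\ot P_a)$ gives the class
$f\ot\theta_a$. Its image under $u'$ is the endomorphism
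$$\varphi(v)=\pm\langle\theta_a,v\rangle f|_Z
\pm\langle f,v\rangle\theta_a$$
of $H_a^\bullet$. Here $\langle e,v\rangle=c((-1)^*e\cdot v)$, which is
zero unless the degrees add up to $d$. Since $\theta_ac\ne0$, we can
choose $f$ so that $\varphi(\theta_a)=\theta_a$. As $d\ge1$, the map
$\varphi$ is then a projector onto $\C\theta_a$ on $H^0_a$, it vanishes
on $H^k_a$ for $0<k<d$, and it has rank $\le1$ on $H_a^d$.

On the other hand, our factorization shows that $\varphi$ is a linear
combination of the operators induced by the isomorphisms
$N_b\simeq N$, $b\in\Gamma$. If $\Gamma=0$ then $\varphi$ is the
identity, and the proposition follows.

Suppose that $\Gamma\ne0$. Let $\rho:J'\to J$ be the isogeny with
$\rho_*\O_{J'}=\bigoplus_{b\in\Gamma}P_b$. By \ref{hom} it splits over
$Z$. Let $Z'$ be a lift of $Z$. Each $b\in\Gamma$ lifts uniquely to a
translation preserving $Z'$. These translations preserve $\rho^*M$, so
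$\Gamma$ acts projectively on
$$H^0(\rho^*M)=\bigoplus_{b\in\Gamma}H^0(M\ot P_b),$$
permuting the summands simply transitively. This is a twisted regular
representation. So it contains a direct sum $U_1\oplus U_2$ of two
irreducible ones, and it is generated by $\theta$.

For general $a'\in J'$ and $a=\rho(a')$, restriction to $Z'+a'$ is an
equivariant map $H^0(\rho^*M)\to H^0_a$ which is nonzero on $U_1$ and
on $U_2$. Its image is generated by $\theta_a$. It is irreducible,
because the twisted group algebra contains a rank one projector onto
$\C\theta_a$. By Schur's lemma $U_1\simeq U_2$, and the two restriction
maps are proportional. So if $s_1\in U_1$ and $s_2\in U_2$ are
corresponding nonzero sections, then $s_1/s_2$ is constant on a general
translate of $Z'$. As $Z'$ generates $J'$, this function is constant, a
contradiction.

\subsection{Lemma.}\label{nondeg} For every three-dimensional subspace
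$\Pi\subset T_0J$ there is a component of $Z_{\rm red}$ whose general
tangent space meets $\Pi$ in zero.

\emph{Proof of the lemma.} Let $E\subset H^1(\O_J)$ be the complex
conjugate of $\Pi^\perp\subset H^0(\Omega^1_J)$. If the lemma fails
then $\bigwedge^dE$ vanishes on a resolution of $Z$. So it vanishes in
$H^d(Z,\C)$ (\cite{De}, 8.2.7), and hence in $H^d(\O_Z)$. Therefore
$\bigwedge^dE\cdot c=0$ in $H^1(I(2\Theta))^*$.

By \eqref{gysin},
$H^{g-2-k}(I(2\Theta))^*=IH^{1,k}(\Theta)/H^{1,k}(J)$ for
$1\le k\le d+1$, and $c$ is a nonzero element of this space for $k=1$.
So it suffices to show that for $k\le d$ no nonzero element of it is
killed by $E$. Since $H^{1,\bullet}(J)$ is free, hence injective, over
$\bigwedge E$, such an element would lift to a class in
$IH^{1,k}(\Theta)$ killed by $E$.

Let $\O_0$ be the completed local ring of $\Pic^0(J)$ at the origin.
By the linearity theorem (\cite{GL}, \cite{PS}), the family
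$IH^{1,\bullet}(\Theta,\LL_P)$ is computed over $\O_0$ by the complex
$IH^{1,\bullet}(\Theta)\ot\O_0$, whose differential is the cup product
with the tautological element of $H^1(\O_J)\ot\O_0$. Keep its terms of
degree $\le g-2$. By \eqref{gysin} and \ref{jump}, for $i\ge1$ its
fibres are exact in degree $g-2-i$ off a set of codimension $\ge i+2$.
So it is a free resolution of a module having depth $\ge2$ at all
primes of height $\ge2$.

As $E$ is cut out by three linear forms, the restriction of the
resolution to $E$ is still exact in degrees $\le g-4=d$. A class killed
by $E$ is a constant cycle there, while all boundaries vanish at the
origin. So this class is zero.

\subsection{}\label{p2p}\emph{Proof of Proposition \ref{p2}.}

Suppose that $V$ contains an integral threefold $W$. Then addition maps
the scheme $Z\times W$ into $\Theta$. By \ref{nondeg}, $Z_0+W=\Theta$
for some component $Z_0$. A summand of an ample divisor with rational
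singularities is geometrically nondegenerate (\cite{Sch}, Theorem 1).
So $Z_0+W=\Theta$ for every component $Z_0$ (\cite{D2}, 2.7).

Let $\omega_{\wt W}$ denote the direct image of the canonical bundle of
a resolution of $W$, and similarly for $Z_0$. The map $c$ and the trace
for $Z\times W\to\Theta$ give a morphism
\begin{equation}\label{trace}
M^2*\omega_{\wt W}\to\omega_Z*\omega_{\wt W}\to\omega_\Theta=M/\O_J.
\end{equation}
The groups $\Hom(M^2*\omega_{\wt W},M)$ and
$\Ext^1(M^2*\omega_{\wt W},\O_J)$ are dual to $H^g$ and $H^{g-1}$ of
two line bundles on $J\times\wt W$. Both bundles are ample along $J$,
and $g-1>3$. So both groups vanish, and \eqref{trace} is zero.

By \eqref{S1}, $c$ is nonzero on $F_1\cC\subset\O_S(2\Theta)$. In a
composition series of $\cC$ take the first term $\cC_k$ with
$c(F_1\cC_k)\ne0$. Then $c$ induces a nonzero map
$F_1\cC'\to\omega_Z$, where $\cC'=\cC_k/\cC_{k-1}$. So the simple Hodge
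module $\cC'$ is supported on a component $Z_0$, and
$H^d(F_1\cC')\ne0$. Hence $H^d(J,\cC')\ne0$, which means that $\cC'$
has constant coefficients. Thus $F_1\cC'$ is a sum of copies of
$\omega_{\wt Z_0}$. On one of them $c$ is a nonzero multiple of the
natural map to $\omega_Z$.

For general $P$ we have
$H^1(F_1\cC_{k-1}\ot P)=H^1(I(2\Theta)\ot P)=0$. So every section of
$\omega_{\wt Z_0}\ot P$ is the image under $c$ of a section of
$M^2\ot P$. Since \eqref{trace} is zero, the trace
$$H^0(\omega_{\wt Z_0}\ot P)\ot H^0(\omega_{\wt W}\ot P)\to
H^0(\omega_\Theta\ot P)$$
vanishes. But $\wt Z_0\times\wt W\to\Theta$ is generically finite and
surjective, and $\Theta$ has rational singularities. So this trace is
onto, a multiple of the pull-back being its right inverse. As
$H^0(\omega_\Theta\ot P)\ne0$, we have a contradiction.

\section{Concluding remarks.}

\subsection{} Theorem \ref{t2}(b) says that a simple principally
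polarized abelian variety of dimension $\ge5$ has a locally factorial
theta divisor unless it is a Jacobian. For non-simple $J$ the condition
$A(J)\ne0$ alone does not suffice. Debarre \cite{D1} studied the
varieties $J=X+Y$ in which the complementary subvarieties $X$ and $Y$
have type $(1,\dots,1,2)$. Take both general and of dimension $\ge2$.
Then $\theta=s_1s_1'+s_2s_2'$, so $\Theta$ contains the divisor
$X+\{s_1'=s_2'=0\}$. By the computation in \ref{jump} its class is not
in $[\Theta]\cdot H^2(J,\Q)$. Hence $A(J)\ne0$ and $\nu\ne-1$ on
$A(J)$, so $J$ is not a Jacobian.

\subsection{} The theorem of \cite{BP} holds in every characteristic.
Our converse uses Hodge theory and the results listed in \ref{tools},
and we do not know whether it remains true in positive characteristic.

\end{document}
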